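\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hw}{\operatorname{hw}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{Exact Lagrangian immersions, double points, and the Kervaire sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a closed orientable $n$-manifold, $n>2$, $n\ne 4$, with an exact Lagrangian immersion into $\C^n$ that has a single transverse double point, of Maslov grading different from $1$. We prove that $K$ is diffeomorphic to $S^n$. In particular the Kervaire sphere is excluded whenever it is exotic. More generally, a generic exact Lagrangian immersion of an exotic $n$-sphere, $n\ge5$, has a double point of grading less than $n/2$. This bound is optimal for spheres that bound parallelizable manifolds.
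\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main result}
Identify $\C^n$ with $T^*\R^n$, with coordinates $x+iy$. An immersion $f\colon K\to\C^n$ of a closed $n$-manifold is \emph{exact Lagrangian} when $f^*(y\,dx)=dz$ for a function $z$ on $K$. We make the generic assumptions that all self-intersections are transverse double points and that $z$ separates their preimages. Then $(f,z)$ is a Legendrian embedding into $J^1\R^n$ whose Reeb chords are the double points. Each double point $a$ has a Maslov grading $|a|$, an integer modulo the Maslov number of $f$. The double point of the Whitney sphere has grading $n$.

\begin{Theorem}\label{Thm:Main}
Let $K$ be a closed orientable $n$-manifold, $n>2$, $n\neq4$. Suppose that $K$ has an exact Lagrangian immersion into $\C^n$ with exactly one double point $a$, and that $|a|\ne1$. Then $K$ is diffeomorphic to the standard sphere $S^n$.
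\end{Theorem}

We deduce this from a result which allows any number of double points.

\begin{Theorem}\label{Thm:Many}
Let $f\colon\Sigma\to\C^n$ be an exact Lagrangian immersion of a homotopy $n$-sphere, $n\ge5$. If every double point has grading at least $n/2$, then $\Sigma$ is diffeomorphic to $S^n$ and the stable Gauss map $\Sigma\to U/O$ is null-homotopic.
\end{Theorem}

Write $bP_{n+1}$ for the group of homotopy $n$-spheres that bound parallelizable manifolds.

\begin{Example}
Let $n=2j-1\ge5$. Any $\Sigma\in bP_{n+1}$ bounds a parallelizable manifold $W$ made of a ball and $j$-handles \cite{KM}. Draw the framed attaching spheres on the Legendrian lift of the Whitney sphere. Since $TW\otimes\C$ is trivial, the $h$-principle for subcritical isotropic embeddings supplies surgery disks for them. Each Legendrian ambient surgery creates one Reeb chord, of grading $j-1$ \cite[Section 4]{DR}. So $\Sigma$ has an immersion with gradings $n$ and $(n-1)/2$ only, and the bound in Theorem \ref{Thm:Many} is optimal whenever $bP_{n+1}\neq0$.
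\end{Example}

\subsection{Context}
Ekholm and Smith \cite{ES1} proved Theorem \ref{Thm:Main} for even $n>4$, with the hypothesis in the form $\chi(K)\ne-2$. In \cite[Theorem 1.1]{ES2} they showed for all $n>2$ that $|a|\neq1$ forces $K$ to be a homotopy sphere and $|a|=n$. They also showed that $K\in bP_{n+1}$, provided the stable Gauss map is that of the Whitney sphere. The grading hypothesis is needed: by \cite{EEMS}, every odd-dimensional homotopy sphere has an exact Lagrangian immersion with one double point. If the Legendrian lift has an exact filling, then $K$ was shown to be standard in \cite{CDGG}.

For odd $n$ these results leave the Gauss map hypothesis and the whole group $bP_{n+1}$. For $n=4k-1$ this group is detected by the signature. For $n=4k+1$ it is generated by the Kervaire sphere, which has order at most two, and which is standard exactly when there is a closed framed $(n+1)$-manifold of Kervaire invariant one \cite{KM}. The related constraints on nearby Lagrangian spheres in \cite{Ab,AACK,AG} concern framed bordism classes and normal invariants, so they do not see $bP_{n+1}$ either.

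Theorem \ref{Thm:Main} leaves the case $n=4$. There $K$ is homeomorphic to $S^4$, by \cite{ES2} and Freedman's theorem. Our arguments only detect the $h$-cobordism class of $K$, and we do not determine its smooth structure in that dimension.

\subsection{About the proof of Theorem \ref{Thm:Many}}
We first find a generating function $F$ for the Legendrian lift, defined on a bundle of $h$-cobordisms $E\to S^n$. This uses Guillermou's doubling construction \cite{Gu} and a theorem of Courte and Shende \cite{CS}. There is one obstruction. As in Kragh's work on Lagrangian disks \cite{Kr}, see also \cite{ACGK}, it lies in the kernel of the Hatcher--Waldhausen map, and we show that this kernel is zero.

Next we deform the fiberwise gradient of $F$ to a vector field without zeros. The zero set of the deformation is a framed manifold $W$ with boundary $\Sigma$. The difference function $F(\xi)-F(\eta)$ changes sign when $\xi$ and $\eta$ are exchanged. We use this to identify the surgery obstruction of $W$ with an invariant, of the kind introduced by Browder and Livesay \cite{BL}, of the fiberwise configuration space of two points in $E$.

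That invariant vanishes when $E$ is trivial. Since $E$ has finite order, the signature of $W$ is zero. Finite order says nothing about the Arf invariant. For this we replace $E$ by a bundle with a free involution, using a geometric form of the proofs of the Kahn--Priddy theorem by Segal and Waldhausen \cite{Se,W2}. The use of that theorem to study the Kervaire invariant goes back to Jones and Rees \cite{JR}. The configuration space now carries an action of the dihedral group of order eight. We show that the Arf invariant vanishes if a certain characteristic number of a \emph{closed} framed $(n+1)$-manifold does. That number is zero whenever the Kervaire sphere is exotic.

\subsection{Organization of the paper}
Section \ref{Sec:GF} constructs the generating function. Section \ref{Sec:Cob} studies the framed filling and proves the two theorems. Both sections use a purely topological result whose proof is postponed: Theorem \ref{Thm:Arf} is proved in Section \ref{Sec:Arf}, and Theorem \ref{Thm:HW} in Section \ref{Sec:HW}.

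\section{Generating functions from sheaf theory}\label{Sec:GF}
In this section $\Lambda\subset J^1\R^n\subset J^1S^n$ is the Legendrian lift of an immersion as in Theorem \ref{Thm:Many}. After a small perturbation, $\Lambda$ is real analytic and its chords have distinct lengths.

\subsection{Simple sheaves}
A \emph{simple sheaf on $\Lambda$} will mean a compactly supported complex of sheaves on $\R^n\times\R$, microsupported on $\Lambda$ and simple along it. Across a smooth sheet of the front there is a map from the stalk above to the stalk below. Its fiber, the microstalk, is $\Z[-i]$, where $i$ is a Maslov potential. If a chord $a$ joins sheets that are the graphs of functions $g_+>g_-$, with potentials $i_\pm$, then
\begin{equation}\label{Eq:grading}
|a|=i_+-i_-+\operatorname{index}_a(g_+-g_-)-1.
\end{equation}

\begin{Lemma}\label{Lem:Zsheaf}
There is a simple sheaf $\FF$ of $\Z$-modules on $\Lambda$.
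\end{Lemma}

\begin{proof}
Let $\Lambda_t$ be the translate of $\Lambda$ by $t$ in the $z$-direction. Since $\Lambda$ is $2$-connected, the doubling construction \cite[Parts 10 and 11]{Gu} gives a simple sheaf on $\Lambda\cup\Lambda_t$ for small $t>0$. Its potential on $\Lambda_t$ exceeds that on $\Lambda$ by one. By \cite{GKS} the sheaf persists under Legendrian isotopy, hence until $t$ reaches the length $t_0$ of a chord $a$.

To pass $t_0$, apply the lift of a path of linear symplectic maps, and a small isotopy away from $a$, to arrange the following. The two branches at $a$ are the $1$-jets of functions $g_\pm$ on a disk $D$, and $g_+-g_-$ has a nondegenerate maximum $t_0$ at the center. For $t$ near $t_0$, the front meets a box $D\times[z_0,z_1]$ only in the graphs of $g_+$ and $g_-+t$.

Take $t$ slightly less than $t_0$. Near $\pa D$ the second graph is the higher one. There the sheaf is a diagram $\LL_2\to\LL_1\to\LL_0$ of local systems on $S^{n-1}$, listed from top to bottom. The composite $\LL_2\to\LL_0$ extends over $D$, so its fiber $Q$ is constant. Moreover $Q$ is an extension of the microstalks $m_+$ and $m_-$ at the two graphs, and $m_+\cong m_-[n-|a|]$ by \eqref{Eq:grading}. The diagram is recovered from the map $Q\to m_+$ by a pushout. The obstruction to extending this map over $D$ lies in
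\[
H^{n-1}\bigl(S^{n-1};\Ext^{1-n}(Q,m_+)\bigr),
\]
which vanishes because $|a|\ne1$. Raise the second graph inside the box until it clears the first, and fill the box with the extended diagram. This gives a simple sheaf on a link isotopic to $\Lambda\cup\Lambda_t$ with $t$ slightly greater than $t_0$.

After finitely many such steps, a horizontal hyperplane separates the two fronts. The sheaf vanishes along it, and the part below is $\FF$.
\end{proof}

\begin{Lemma}\label{Lem:Ssheaf}
There is a simple sheaf of spectra on $\Lambda$.
\end{Lemma}

\begin{proof}
Let $k$ be a field and $\mathcal{E}=R\mathrm{Hom}_k(\FF\otimes k,\FF\otimes k)$. Li \cite{Li} shows that $\dim H^i\mathcal{E}$ is at most the number of chords of grading $n-i$, and that there is an exact triangle
\[
\mathcal{E}^\vee[-n-1]\longrightarrow\mathcal{E}\longrightarrow C^*(\Lambda;k).
\]
The first statement gives $H^i\mathcal{E}=0$ for $i>n/2$. The second then shows that $H^i\mathcal{E}\to H^i(\Lambda;k)$ is injective for $i\le n/2$. So $\mathcal{E}=k$ for every $k$, and therefore $R\mathrm{Hom}(\FF,\FF)=\Z$.

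Choose a finite triangulation of $S^{n+1}\supset\R^{n+1}$ adapted to the front, and regard $\FF$ as a diagram of perfect complexes indexed by the simplices. The Postnikov tower of the sphere spectrum $\bS$ consists of square-zero extensions. The obstruction to lifting the diagram from $\tau_{\le i-1}\bS$ to $\tau_{\le i}\bS$ lies in $\Ext^{i+2}(\FF,\FF\otimes^L\pi_i\bS)$, cf.\ \cite[Section 16.2]{Lu}, and this group is zero. In the limit we get a constructible sheaf $\widetilde\FF$ of bounded below spectra with $\widetilde\FF\otimes\Z=\FF$. Its stalks and microstalks are bounded below, and their homology is given by those of $\FF$. So $\widetilde\FF$ has the same support and microsupport as $\FF$, and its microstalks are spheres.
\end{proof}

\subsection{Bundles of $h$-cobordisms}

\begin{Definition}
An \emph{$h$-cobordism bundle} is a smooth fiber bundle $E\to S^n$ whose fibers are compact $h$-cobordisms between closed manifolds. The fiber dimension $N$ is always taken large. We call $E$ \emph{highly connected} if its fibers are $n$-connected. A \emph{height function} is a map $F\colon E\to[-1,1]$ with $F^{-1}(\pm1)=\pa_\pm E$ whose fiberwise gradient $\nabla F$ is nonzero on $\pa E$ and transverse to zero. It is a \emph{generating function} if the usual Legendrian immersion of $\{\nabla F=0\}$ into $J^1S^n$ is an embedding.
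\end{Definition}

We recall the theorem of Courte and Shende. Let $G$ be the monoid of stable self-equivalences of spheres. A simple sheaf of spectra on a closed Legendrian in $J^1M$ determines a null-homotopy of the composite of its stable Gauss map with
\[
U/O\simeq B(\Z\times BO)\longrightarrow B(\Z\times BG).
\]
By a \emph{lift} we mean a lift of this to a null-homotopy of the Gauss map itself. By \cite[Theorem 1]{CS}, every sheaf with a lift comes from a generating function $g\colon M\times\R^k\to\R$ which is tame, that is, a fibration at infinity. Up to a shift, the stalk at $(x,z)$ is the stable cohomotopy spectrum of $(\{g_x\le z\},\{g_x\ll0\})$. Where the Legendrian is graphical, a lift amounts to a stable vector bundle $\nu$ with an identification of the microstalk with the dual of $S^\nu$. This $\nu$ is the negative eigenbundle of the fiberwise Hessian of $g$.

\begin{Lemma}\label{Lem:compact}
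Let $g$ be a tame generating function over $S^n$ whose sheaf vanishes for $z\gg0$. After stabilization, a neighborhood of the fiberwise critical points of $g$ and their connecting trajectories is part of a highly connected $h$-cobordism bundle $E$ with $\pa_-E=S^n\times S^{N-1}$. The function extends to $E$ with no new fiberwise critical points and is constant on each of $\pa_\pm E$.
\end{Lemma}

\begin{proof}
Stabilize so that all indices and coindices are large. For $c\gg0$, tameness gives a vertical gradient-like vector field on $\{|g|\le c\}$ for which the union $T$ of all trajectories not running from bottom to top is compact. The level $L=\{g=-c\}$ has stably trivial vertical tangent bundle. Adding $r$ positive squares to $g$ replaces $L$ by $L\times\R^r$. So we may assume that a neighborhood of $T\cap L$ in $L$ embeds fiberwise as an open subset of $S^n\times S^{N-1}$. Take the union of $T$ and the trajectories through this neighborhood, and glue it to $(S^n\times S^{N-1}-T\cap L)\times[-c,c]$. The fibers of the result have vanishing relative homology and only handles of large index and coindex. Hence they are $h$-cobordisms.
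\end{proof}

Let $\HH$ be the stable space of $h$-cobordisms of a point. We recall the Hatcher--Waldhausen map $\hw\colon G/O\to\HH$, see \cite[Corollary 3.4]{W1} and \cite{Kr}. Given a vector bundle $\nu$ with a fiber homotopy trivialization $S(\nu)\to S^i$, attach to a product cobordism of large dimension a trivial $i$-handle. Then attach a handle with core $D(\nu)$ along an embedding homotopic to the trivialization.

\begin{Theorem}\label{Thm:HW}
The map $\hw_*\colon\pi_m(G/O)\to\pi_m\HH$ is injective for $m\ge4$.
\end{Theorem}

\begin{Proposition}\label{Prop:GF}
The stable Gauss map of $\Lambda$ is null-homotopic. After rescaling, $\Lambda$ has a generating function on a highly connected $h$-cobordism bundle with $\pa_-E=S^n\times S^{N-1}$, where $N$ may be taken arbitrarily large.
\end{Proposition}

\begin{proof}
By \cite{CS} and Lemma \ref{Lem:compact}, it suffices to find a lift for the sheaf of Lemma \ref{Lem:Ssheaf}. For generic $\Lambda$ the maximum of $x_1$ is attained at a single point, on a cusp edge. Nearby there is a ball $B\subset\R^n$ over which the front consists of two disjoint graphs, $D_-$ below $D_+$. Lifts are sections of a bundle with fiber $G/O$. Choose one over the contractible set $\Lambda-\operatorname{int}D_+$, and let $\mu\in\pi_{n-1}(G/O)$ be the obstruction to extending it.

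Pull back the Legendrian, the sheaf and the lift under a map $S^n\to S^n-\operatorname{int}B$ which folds along the equator. The Legendrian is graphical over the fold, so its pull-back is closed and embedded. By \cite{CS} and Lemma \ref{Lem:compact} it has a generating function on an $h$-cobordism bundle.

Over the equator $\pa B$ this function has two critical points, with negative eigenbundles $\nu_\pm$. The microstalks extend over $D_\pm$, which gives fiber homotopy trivializations of $\nu_\pm$. These correspond under the attaching map of the upper handle, since that map is part of the sheaf and so extends over $B$. The trivialization of $\nu_-$ is linear because the lift extends over $D_-$, and $\nu_+$ with its trivialization represents $\pm\mu$. So the bundle over the equator is $\pm\hw(\mu)$. It extends over a hemisphere, hence $\hw(\mu)=0$. Theorem \ref{Thm:HW} gives $\mu=0$.
\end{proof}

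\section{Cobordisms from difference functions}\label{Sec:Cob}
In this section we construct a framed filling of $\Lambda$ and express its surgery obstruction in terms of the bundle $E$. All framings are stable, and $S^n$ has its standard one.

\subsection{Framed fillings}
Let $E$ be any $h$-cobordism bundle with a height function $F$, and let $T_v$ be its vertical tangent bundle. We only consider sections of $T_v$ equal to $\nabla F$ near $\pa E$. A section without zeros is a \emph{direction field}. The zero set of a transverse section, or of a transverse family of sections, is a framed manifold with a map to $E$. Conversely, since $N$ is large, the Pontryagin--Thom construction realizes any framed cobordism of such zero sets over $E$ by a homotopy of sections.

Let $E^{(2)}$ be $E\times_{S^n}E$ with corners rounded symmetrically, so that the diagonal $\Delta\cong E$ meets the boundary transversely. The \emph{difference function} is $\delta(\xi,\eta)=F(\xi)-F(\eta)$. Let $\pa^\pm$ be the part of $\pa E^{(2)}$ where $\pm\delta\ge0$. Before rounding, $\pa^+=\pa_+E\times E\cup E\times\pa_-E$ in each fiber, and the gradient of $\delta$ exits through this set. Since the fibers are $h$-cobordisms, both inclusions $\pa^\pm\subset E^{(2)}$ are homotopy equivalences.

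For a section $s$, let $\Delta_s$ be obtained from $\Delta$ by moving the second point slightly along $s$. Its boundary lies in the interior of $\pa^-$.

\begin{Lemma}\label{Lem:field}
There are a direction field $s$ and a homotopy of pairs $\Gamma_0\colon (E,\pa E)\times[0,1]\to(E^{(2)},\operatorname{int}\pa^-)$, from $\Delta_s$ to a map into $\operatorname{int}\pa^-$, such that $\Gamma_0$ meets $\Delta$ transversely in a closed framed $(n+1)$-manifold which is framed null-bordant over $E$.
\end{Lemma}

\begin{proof}
Deform $\Delta_{\nabla F}$ into $\operatorname{int}\pa^-$ by a generic homotopy of pairs. The preimage of $\Delta$ is a framed null-bordism $W_0$ of $\{\nabla F=0\}$ over $E$. Realize $W_0$ by a homotopy from $\nabla F$ to a direction field $s$. Let $\Gamma_0$ be the reverse of the second homotopy followed by the first. It meets $\Delta$ in the double of $W_0$.
\end{proof}

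\subsection{Splittings of the configuration space}\label{ssec:split}
From now on $n=2j-1$ and $l=N+j-1$. Coefficients are in $\Q$ if $j$ is even and in $\Z_2=\Z/2$ if $j$ is odd.

Let $X$ be the oriented real blow-up of $E^{(2)}$ along $\Delta$. This is a compact $(2l+1)$-manifold on which the exchange $\tau$ of the two points acts freely. The new boundary $\pa_0X$ is the unit sphere bundle of $T_v$, with coordinate $v=(\xi-\eta)/|\xi-\eta|$. Given a direction field $s$, put
\[
P_0=\{\langle s,v\rangle\ge0\}\subset\pa_0X,\qquad P=P_0\cup P_1,
\]
where $P_1$ is the proper transform of $\pa^+$. Thus $\pa X=P\cup\tau P$. The map $P_1\to E^{(2)}$ is a homotopy equivalence, and $P_0$ is a disk bundle over $E$. The Thom isomorphism and Poincar\'e duality therefore give
\begin{equation}\label{Eq:homology}
H_k(X,P_1)\cong H_{k+1-N}(E),\qquad H_k(P,P_1)\cong H_k(E,\pa E)\cong H^{n+N-k}(E).
\end{equation}
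If $E$ is highly connected, then $H_j(E)=H_{j+1}(E)=0$ because $j+1<n$. In that case
\begin{equation}\label{Eq:vanish}
H_{l-1}(P,P_1)=H_l(P,P_1)=0,\qquad H_l(X,P)=H_{l+1}(X,P)=0.
\end{equation}

A \emph{splitting} is a set $A=\{g\ge0\}$ with $A\cap\pa X=P$, where $g\circ\tau=-g$ and $0$ is a regular value of $g$ on $X$ and on its faces. Put $Z=\{g=0\}$. Classes in $H^l(A,P)$ restrict to $H^l(Z,\pa Z)$, and we define
\[
b(x,y)=\langle x\cup\tau^*y,[Z]\rangle .
\]
For $j$ even this form is symmetric, since $\tau$ has degree $(-1)^{N+1}$ on $Z$. For $j$ odd it has the quadratic refinement
\[
q(x)=\langle\Nm(x),[Z/\tau]\rangle,
\]
where $\Nm$ is the multiplicative transfer of the double cover. If a generic cycle $C\subset Z$ is dual to $x$, then $q(x)$ counts the $\tau$-orbits in $C\cap\tau C$. The adjoint of $b$ is the boundary map
\[
H^l(A,P)\cong H_{l+1}(X,\tau A)\longrightarrow H_l(\tau A,\tau P).
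\]
Hence \emph{the radical of $b$ is the image of} $H_{l+1}(X,\tau P)\cong H^l(X,P)$.

\begin{Lemma}\label{Lem:beta}
If $E$ is highly connected, then $b$ is nondegenerate. Its signature ($j$ even), or the Arf invariant of $q$ ($j$ odd), is independent of the splitting.
\end{Lemma}

\begin{proof}
Nondegeneracy follows from \eqref{Eq:vanish}. Join two splittings $A$, $A'$ by a generic path of odd functions. This gives $\mathbf{A}\subset X\times[0,1]$, containing $\mathbf{P}=P\times[0,1]$. In the exact sequence
\[
H^l(\mathbf{A},\mathbf{P})\to H^l(A,P)\oplus H^l(A',P)\to H^{l+1}(\mathbf{A},A\cup A'\cup\mathbf{P}),
\]
the forms $b\oplus-b'$ and $q\oplus q'$ vanish on the image of the first map. The last group is $H_{l+1}(X\times[0,1],\tau\mathbf{A})$. By \eqref{Eq:vanish} it injects into $H_l(\tau\mathbf{A},\tau\mathbf{P})$, the dual of the first group, and the second map becomes the adjoint of the first. So the image is its own orthogonal complement.
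\end{proof}

We write $\beta(E,s)$ for this signature or Arf invariant.

\subsection{The surgery obstruction of the filling}
Let $F$ be a generating function. On the diagonal, $\delta$ has the Morse--Bott critical manifold $\{\nabla F=0\}$, of index and coindex $N$. A chord of grading $d$ gives two further critical points, with nonzero critical values and coindices $N-1+n-d$ and $N+1+d$, by \eqref{Eq:grading}.

Call $F$ \emph{sparse} if $\{\nabla F=0\}$ is a disjoint union of homotopy spheres and if $\delta$, after a small Morse perturbation away from $\Delta$, has no critical point of coindex $l$ off $\Delta$. The function of Proposition \ref{Prop:GF} is sparse, since all its chords have $d\ge j$.

\begin{Proposition}\label{Prop:obstruction}
Let $F$ be a sparse generating function on a highly connected bundle $E$. Let $W$ be the zero set of a generic homotopy $s_t$ from $\nabla F$ to a direction field $s$. Then the signature of $W$ ($j$ even), or its Kervaire invariant ($j$ odd), equals $\pm\beta(E,s)$.
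\end{Proposition}

\begin{proof}
Since $E$ is $(n-1)$-connected, framed surgeries on $W$ along spheres of dimension at most $j$ can be performed over $E$. They are realized by changing $s_t$ relative to its ends. So we may assume that $W$ is $(j-1)$-connected and has three summands $S^j\times S^j$.

The quotient of $\delta$ by the distance to $\Delta$ extends to an odd function on $X$. On $\pa_0X$ it equals $\langle\nabla F,v\rangle$, up to a positive factor. Attach a collar $[0,1]\times\pa_0X$, and extend the function over it by $\langle s_t,v\rangle$. Zero is a regular value, because the Legendrian is embedded and $s_t$ is transverse to zero. After smoothing we obtain a splitting $A=A_\delta\cup A_c$, where $A_c$ is the part in the collar.

We first compute $H^l(A,P)$. For small $\epsilon>0$ put $Y=\{\delta\ge\epsilon\}\cup\pa^+$. Then $H_*(A_\delta\cup P_1,P_1)\cong H_*(Y,\pa^+)$. This vanishes in degree $l$, by sparseness. Since $H_*(E^{(2)},\pa^+)=0$, in degree $l-1$ it equals $H_l(E^{(2)},Y)$. That group also vanishes, by sparseness and because $H_{l-N}(\pa W)=H_{j-1}(\pa W)=0$.

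The fibers of $A_c\to[0,1]\times E$ are spheres $S^{N-1}$ over $W$ and disks elsewhere. The Leray spectral sequence gives $H^l(A,A_\delta\cup P_1)\cong H^j(W,\pa W)$. Together with \eqref{Eq:vanish}, these computations yield
\begin{equation}\label{Eq:iso}
H^j(W,\pa W)\cong H^l(A,P).
\end{equation}
The same construction applies to a homotopy of the family $s_t$, compatibly with restriction to its two ends.

We now have two nondegenerate quadratic forms on $H_j(W)\cong H^j(W,\pa W)$. One is the self-intersection or Kervaire form $q_W$. The other, $q_A$, is $b(x,x)$ or $q(x)$, transported by \eqref{Eq:iso}. Suppose that $q_W(\gamma)=0$ for an integral class $\gamma$. Then we can do framed surgery on a sphere representing $\gamma$. The trace of the surgery gives a cobordism of splittings $\mathbf{A}$ from $A$ to some $A'$. The class dual to the core of the handle extends $\gamma$ over $\mathbf{A}$ and vanishes on $A'$. Hence $q_A(\gamma)=0$.

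For $j$ even, the rational points are Zariski dense in the irreducible quadric $\{q_W=0\}$, so $q_A$ is a nonzero multiple of $q_W$. For $j$ odd, let $r\ge6$ be the rank. Each form has $2^{r-1}\pm2^{r/2-1}$ zeros and the zero sets are nested, so the forms differ at no more than $2^{r/2}$ points. A nonzero polynomial function of degree at most two on $\Z_2^r$ is nonzero at no fewer than $2^{r-2}$ points. Thus $q_A=q_W$.
\end{proof}

\subsection{A free involution}

\begin{Lemma}\label{Lem:free}
Let $\Lambda$ be as in Proposition \ref{Prop:GF}. There is a highly connected $h$-cobordism bundle $E'$, with a free fiberwise involution preserving $\pa_\pm E'$, which carries a sparse generating function whose fiberwise critical set is three copies of $\Lambda$. The function is invariant near $\pa E'$.
\end{Lemma}

\begin{proof}
Cap $\pa_-E$ with $S^n\times D^N$ and attach an open collar to $\pa_+E$. This gives a bundle $\mathbb{D}$ with contractible fibers and a section $0$. It carries a proper function $f\ge0$, equal to $|\xi|^2$ near $0$, with fiberwise critical set $0\sqcup\Lambda$. Recall that $\Lambda$ lies over a disk in $S^n$. Moving this disk off itself by an isotopy gives a second such function $f'$ on $\mathbb{D}$, with critical set $0\sqcup\Lambda'$, where $\Lambda'$ lies over a disjoint disk.

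Change $f'$ near $0$ to a proper function $g\ge0$ on $\mathbb{D}-0$ whose critical set consists of $\Lambda'$ and a Morse--Bott minimum $g=0$ on a small round sphere $S$. For $\epsilon$ small and $c$ large, put
\[
E'=\{\epsilon\le f(\xi)+g(\eta)\le c\}\subset\mathbb{D}\times_{S^n}(\mathbb{D}-0).
\]
Its fiber is $S^{N-1}\times S^N\times[0,1]$, as one sees over a point outside both disks. The fiberwise critical set of $f+g$ on $E'$ is $(0\times\Lambda')\sqcup(\Lambda\times S)$. Near $\Lambda\times S$, add a small multiple of a linear function on $S$. This replaces $\Lambda\times S$ by two translates of $\Lambda$ whose indices differ by $N-1$.

The chords within each of the three copies have the original gradings. The critical points of the difference function which involve both translates have coindex within a bounded distance of $N$ or $3N$, whereas now $l=2N+j-1$. So the function is sparse.

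It remains to find the involution. Let $M=\{f(\xi)+f(\eta)\le c\}\subset\mathbb{D}\times_{S^n}\mathbb{D}$. Up to rounding corners, $E'$ is the complement in $M$ of tubular neighborhoods of $\mathbb{D}\times0$ and of a sphere linking it at the origin. We claim that $\mathbb{D}\times0$ is fiberwise isotopic to the diagonal, through submanifolds containing the origin and transverse to $\pa M$.

To see this, use the graphs of a contraction $\phi_t$ of $\mathbb{D}$ onto $0$ which first compresses the open collar monotonically into a short one, and then contracts the resulting compact bundle within itself. A large $c$ is a fiberwise regular value of every $f+f\circ\phi_t$, which proves the claim. By isotopy extension, $E'$ is the complement in $M$ of tubular neighborhoods of the diagonal and its linking sphere. These may be chosen invariant under exchange of the factors, which then acts freely on $E'$. The last assertion follows from uniqueness of collars.
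\end{proof}

\begin{Theorem}\label{Thm:Arf}
Let $j$ be odd, and suppose that every closed framed $2j$-manifold has Kervaire invariant zero. If a highly connected $h$-cobordism bundle $E\to S^{2j-1}$ has a free fiberwise involution preserving $\pa_\pm E$, then $\beta(E,s)=0$ for some direction field $s$.
\end{Theorem}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Thm:Many}]
Proposition \ref{Prop:GF} gives the statement on the Gauss map, and a generating function on a bundle $E$. By Lemma \ref{Lem:field}, the framed manifold $\Lambda\cong\Sigma$ bounds a framed manifold $W$. If $n$ is even we are done, since then $bP_{n+1}=0$ \cite{KM}.

Let $n=2j-1$ with $j$ even. By Igusa's stability theorem \cite{Ig}, $E$ is classified by an element of $\pi_n\HH$. This group is torsion because $\hw$ is a rational equivalence \cite{Bo}. So the pull-back $E_m$ of $E$ under a map $S^n\to S^n$ of some degree $m>0$ is a product. Choose this map to be an orientation preserving $m$-fold cover over a disk containing the projection of $\Lambda$. Then $E_m$ has a sparse generating function with critical set $m$ copies of the framed manifold $\Lambda$.

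The product $E_m$ also has a height function without critical points; let $s$ be its gradient. Proposition \ref{Prop:obstruction} applied to this function gives $\beta(E_m,s)=0$. Applied to the first function, it shows that $m$ copies of $\Lambda$ bound a framed manifold of signature zero. Closed framed manifolds have signature zero, so $m\cdot\operatorname{sign}(W)=0$. By \cite{KM}, $\Sigma$ is standard.

Finally let $j$ be odd. If some closed framed $2j$-manifold has Kervaire invariant one, then $bP_{n+1}=0$. Otherwise Lemma \ref{Lem:free}, Theorem \ref{Thm:Arf} and Proposition \ref{Prop:obstruction} show that three copies of $\Sigma$ bound a framed manifold of Kervaire invariant zero. Hence $\pm\Sigma\pm\Sigma\pm\Sigma=0$ in $bP_{n+1}$. This group has order at most two, so $\Sigma$ is standard.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By \cite[Theorem 1.1]{ES2}, $K$ is a homotopy sphere and $|a|=n$. Apply Theorem \ref{Thm:Many} if $n\ge5$, and Perelman's theorem if $n=3$.
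\end{proof}

\section{The Arf invariant and double covers}\label{Sec:Arf}
This section proves Theorem \ref{Thm:Arf}, whose hypotheses are in force throughout. Coefficients are in $\Z_2$.

Let $\sigma$ be the involution and $\bar E=E/\sigma$, and let $w\in H^1(\bar E)$ classify the cover. In degrees less than $n$ we have $H^*(\bar E)=\Z_2[w]$. Choose $s$ and $\Gamma_0$ for $\bar E$ as in Lemma \ref{Lem:field}, and lift $s$ to $E$. Let $\bar X$ and $\bar P$ be the spaces of Section \ref{ssec:split} for $\bar E$. We also write $w$ for its pull-back to $\bar X$ under the first projection.

Let $X'$ be the blow-up of $E^{(2)}$ along both the diagonal and the graph of $\sigma$. The dihedral group generated by $\tau$, $\sigma_1=(\sigma,1)$ and $\sigma_2=(1,\sigma)$ acts freely on $X'$. We have double covers
\[
X'\longrightarrow X''=X'/\langle\sigma_1\sigma_2\rangle\longrightarrow\bar X,
\]
and the first is classified by $w$. Given a splitting $\bar A$ of $\bar X$, which we take to be a product near $\pa_0\bar X$, we write $A',P'$ and $A'',P''$ for the preimages of $\bar A,\bar P$. The forms on the three spaces are defined as in Section \ref{ssec:split} and decorated in the same way. The description of the radical given there applies to each of them.

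\subsection{The quadratic form on the radical}

\begin{Lemma}\label{Lem:number}
If $M$ is a closed framed $2j$-manifold and $t_1,t_2\in H^1(M)$, then $(t_1t_2)^j[M]=0$.
\end{Lemma}

\begin{proof}
Call a polynomial in $t_1,t_2$ \emph{hit} if it is a sum of terms $Sq^ih$ with $i>0$. Hit polynomials vanish on $[M]$, and squares of positive degree are hit. With $u=t_1t_2$ we have
\[
Sq^{2i}(uh^2)=u\,(Sq^ih)^2+(u\,Sq^{i-1}h)^2 .
\]
So if $u^k$ is hit, then so is $u^{2k+1}$. It follows that $u^j$ is hit unless $j+1$ is a power of two.

Suppose that $j+1$ is a power of two, and let $q_M$ be the Kervaire form. Changing the framing by $g\colon M\to O$ changes the Kervaire invariant by $q_M(g^*\Omega v_{j+1})$, where $\Omega v_{j+1}\in H^j(O)$ is the suspension of the Wu class \cite{Br,JR}. By hypothesis this number always vanishes. Here $v_{j+1}\equiv w_{j+1}$ modulo decomposables. So the primitive class $\Omega v_{j+1}$ pulls back to $t^j$ under the reflection map $\R P^\infty\to O$. Taking for $g$ the reflection maps of $t_1$ and $t_2$, and their product, we find
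\[
q_M(t_1^j)=q_M(t_2^j)=q_M(t_1^j+t_2^j)=0.
\]
Since $q_M$ refines the cup product, the lemma follows.
\end{proof}

\begin{Lemma}\label{Lem:radical}
The form $\bar q$ vanishes on the image of $H^l(\bar X,\bar P)$.
\end{Lemma}

\begin{proof}
This image is the radical, so $\bar q$ is linear on it. By duality and \eqref{Eq:homology} there is an exact sequence
\[
H_{j+1}(\bar E)\longrightarrow H_{l+1}(\bar X,\tau\bar P)\cong H^l(\bar X,\bar P)\longrightarrow H^j(\bar E),
\]
with outer terms $\Z_2$. So there are two classes to check.

\emph{The first class.} It is represented by the sphere bundle $\pa_0\bar X$ over a closed submanifold $Y^{j+1}\subset\bar E$, pushed into the collar. This cycle meets $\bar Z$ in the $\tau$-invariant manifold $C=S(s^\perp)|_Y$. The normal bundle of $C$ in $\bar Z$ is $\nu_Y\oplus\R$, where $\nu_Y$ is the normal bundle of $Y$ in $\bar E$. If we push $C$ off itself by a section $\varphi$, the result meets its image under $\tau$ in the zeros of $\varphi-\varphi\circ\tau$. Let $\omega$ be the line bundle of the double cover defined by $\tau$. Integrating over the fibers of the projective bundle $C/\tau\to Y$, we obtain
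\[
\bar q=w_l\bigl((\nu_Y\oplus\R)\otimes\omega\bigr)[C/\tau]=w_{j+1}(\nu_Y-s^\perp)[Y]=w_{j+1}(-TY)[Y].
\]
This is zero, since the top normal Stiefel--Whitney class of a closed manifold vanishes.

\emph{The second class.} Let $y$ be the intersection of $\Gamma_0$ with the diagonal; generically it is embedded there. Since $y$ is framed, its normal bundle $\nu_y$ in $\bar E$ is stably isomorphic to $s^\perp$. Both have the large rank $N-1$, so they are isomorphic. We may therefore arrange that near $y$, in a tubular neighborhood of the diagonal, $\Gamma_0$ is the graph of a linear map $T_v\to\nu_y$ with kernel $\R s$. In this model $\Gamma_0$ meets $\tau\Gamma_0$ only in the directions $v=\pm s$, hence not on $\bar Z$.

Remove a much smaller neighborhood of $y$ from $\Gamma_0$, and glue in the small normal sphere bundle of the diagonal over a framed null-bordism of $y$. Extend the end $\Delta_s$ radially to the section $v=-s/|s|$ of $\pa_0\bar X$. We get a compact manifold $\Gamma\to\bar X$ with boundary in the interior of $\tau\bar P$. Stably $T\Gamma$ is the sum of $\R^{n+1}$ and the pull-back of $T_v$ under the first projection. The class $[\Gamma]\cap w^j$ maps to $w^j\in H^j(\bar E)$, and we take it as the second class.

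After a small perturbation, the pairs of points $(\gamma,\gamma')$ of $\Gamma$ whose images are exchanged by $\tau$ form a closed manifold with a free involution. Let $\hat M\to\bar X/\tau$ be the quotient, and let $M\subset\hat M$ be the preimage of $\bar Z/\tau$. Write $T_v^!$ for the direct image of $T_v$ under the double cover, so that $T_v^!\otimes\omega\cong T_v^!$. Stably,
\[
T\hat M=\bigl(T_v^!+(n+1)(1+\omega)\bigr)-\bigl(T_v^!+n\bigr)\otimes\omega=(n+1)+\omega .
\]
The normal bundle of $M$ in $\hat M$ is $\omega$, so $M$ is a closed stably parallelizable $2j$-manifold. It is dual to the multiplicative transfer of the class dual to $\Gamma$. Since $\Nm$ is multiplicative,
\[
\bar q\bigl([\Gamma]\cap w^j\bigr)=\Nm(w)^j[M]=w_2(\zeta)^j[M].
\]
Here $\zeta$ is the flat plane bundle on $\bar X/\tau$ given by the standard representation of the dihedral group.

By the choice of the model near $y$, the manifold $M$ is the disjoint union of two closed parts. One lies close to the diagonal. On the other, both $\gamma$ and $\gamma'$ belong to $\Gamma_0$. A collar of $\pa_0\bar X$ lifts $\tau$-equivariantly to $X''$. The homotopy $\Gamma_0$ also lifts, since it starts at the diagonal, and the lifts of $\gamma$ and $\gamma'$ are exchanged either by $\tau$ or by $\tau\sigma_1$. So on each component of $M$, the structure group of $\zeta$ reduces to $\langle\sigma_1\sigma_2,\tau\rangle\cong\Z_2^2$ or to $\langle\tau\sigma_1\rangle\cong\Z/4$. In the first case $\zeta$ is a sum of line bundles, and Lemma \ref{Lem:number} applies. In the second, $w_2(\zeta)$ is the reduction of an integral torsion class. In both cases $w_2(\zeta)^j$ vanishes on the component.
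\end{proof}

\subsection{A Lagrangian subspace}
Put $R=H^l(X'',P'')$. It is a module over $\Z_2[\sigma_1]$, the group ring of $X''\to\bar X$.

\begin{Lemma}\label{Lem:freemodule}
The module $R$ is free.
\end{Lemma}

\begin{proof}
The space $X''$ is the blow-up of $E^{(2)}/\langle\sigma_1\sigma_2\rangle$ along two copies of $\bar E$, which $\sigma_1$ exchanges. So \eqref{Eq:homology} holds for $X''$ with $E$ replaced by $\bar E\sqcup\bar E$. In particular, for $k=l$ and $k=l+1$, the map
\[
\iota_k\colon H_k(\tau P'',\tau P_1'')\longrightarrow H_k(X'',\tau P_1'')
\]
has source and target free of rank one. Since $R\cong H_{l+1}(X'',\tau P'')$, it suffices to show that $\iota_l=\iota_{l+1}=0$.

The source of $\iota_k$ is generated by the cap product of a lift of $[\Delta_s]$ with a power of $w$. The image of this lift in $H_{2j}(\bar E\sqcup\bar E)$ is the intersection of the lifted $\Gamma_0$ with the two copies of $\bar E$. It is a closed framed manifold, so the square $w^{2j}$ vanishes on each of its components. The target of $\iota_k$ is detected by powers of $w$, and hence $\iota_k=0$.
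\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Arf}]
We first choose the splitting. Represent a basis of $H^{l+1}(X'',P'')\cong H_l(X'',\tau P'')$ by relative $l$-cycles, and let $C$ be their image in $\bar X$. Since $\dim\bar X=2l+1$, generically $C\cap\tau C=\varnothing$. So we may choose $\bar A$ disjoint from $C$. Then
\begin{equation}\label{Eq:zero}
H^{l+1}(X'',P'')\longrightarrow H^{l+1}(A'',P'')\quad\text{is zero}.
\end{equation}

The splitting $A'$ extends to a splitting $A$ of $X$, by gluing in the half disk bundle $\{\langle s,v\rangle\ge0\}$ over the graph of $\sigma$. Since $H^k(E,\pa E)=0$ for $k=l-1,l$, excision gives an isometry $H^l(A',P')\cong H^l(A,P)$. So $\beta(E,s)$ is the Arf invariant of $q'$.

Consider the Gysin sequence
\[
H^l(A'',P'')\xrightarrow{\ \pi^*\ }H^l(A',P')\xrightarrow{\ \pi_!\ }H^l(A'',P'')\xrightarrow{\ w\ }H^{l+1}(A'',P''),
\]
and let $L=\operatorname{im}\pi^*=\ker\pi_!$. The form $q'$ vanishes on $L$, because $Z'/\tau\to Z''/\tau$ has degree two. So it has the same Arf invariant as the induced form on $L^\perp/L$. Since $b'(\pi^*x,y)=b''(x,\pi_!y)$, the space $L^\perp$ is the preimage under $\pi_!$ of the radical of $b''$, that is, of the image of $R$.

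By \eqref{Eq:zero}, the image of $R$ lies in $\operatorname{im}\pi_!$. Moreover $R\to H^l(A'',P'')$ is injective. Indeed, a class in its kernel lifts to $H^l(X'',A'')$, while by \eqref{Eq:zero} every class in $H^{l+1}(X'',\tau P'')$ lifts to $H^{l+1}(X'',\tau A'')$. The products of such classes vanish, and the claim follows by Poincar\'e duality. Thus $\pi_!$ induces a $\sigma_1$-equivariant isomorphism $L^\perp/L\cong R$. By Lemma \ref{Lem:freemodule}, the subspace $(1+\sigma_1)(L^\perp/L)$ has half the dimension of $L^\perp/L$.

It remains to see that $q'$ vanishes on this subspace. Let $x\in H^l(A',P')$ be dual to a generic cycle $C_x\subset Z'$, and let $\bar x$ be its transfer to $\bar A$. The number $\bar q(\bar x)$ counts unordered pairs of points of $C_x$ related by one of
\[
\tau,\qquad \sigma_1\tau\sigma_1,\qquad (\tau\sigma_1)^{\pm1}.
\]
The three contributions are $q'(x)$, $q'(\sigma_1x)$ and $b'(x,\sigma_1x)$. Therefore
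\[
q'(x+\sigma_1x)=\bar q(\bar x).
\]
If $x\in L^\perp$, then $\bar x$ lies in the image of $H^l(\bar X,\bar P)$, and the right side vanishes by Lemma \ref{Lem:radical}. Hence $\beta(E,s)=0$.
\end{proof}

\section{The Hatcher--Waldhausen map}\label{Sec:HW}
This section proves Theorem \ref{Thm:HW}. The rational statement is due to B\"okstedt, and results of Rognes in low degrees are summarized in \cite[Appendix B]{Kr}. From now on $\Z_p$ denotes the $p$-adic integers.

\subsection{Reduction to the cokernel of $J$}
We use the following facts.
\begin{enumerate}
\item There is a map of fibrations from $G/O\to BO\to BG$ to $\HH\to QS^0\to A(*)$. It is $\hw$ on the fibers and the standard map on the bases \cite{W1,WJR}, and $\hw$ is a rational equivalence \cite{Bo}.
\item The trace retracts $A(*)$ onto $QS^0$. On $\pi_{m+1}BG=\pi_m^s$, $m\ge2$, it induces multiplication by $\eta$ \cite{BW}.
\item Localize at a prime $p$. There is a map $e\colon G/O\to BSO_\otimes$ whose restriction to $SG$ is, up to inversion, the unit $SG\to BO_\otimes$ followed by the projection. Its fiber $C$ is simply connected and is a retract of $G/O$, and $C\to G/O$ lifts to $\iota\colon C\to SG$. The group $\pi_m^s$ is the sum of $\operatorname{im}J$, of $\pi_mC$, and, if $p=2$ and $m\equiv1,2\pmod 8$, of a group of order two generated by Adams' element $\mu_m$. See \cite[Chapter V]{May} and \cite{Ad}.
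\item The unit $\pi_*^s\to K_*(\Z)$ vanishes on $\pi_*C$ \cite{Mi}. It is nonzero on $\eta\mu_m$, which is detected by $KO$ or by the real $e$-invariant \cite{Ad,Q2}.
\end{enumerate}

By (1), an element of $\ker\hw_*$ is torsion, and we may assume that it is $p$-primary. Since $\pi_mBO\to\pi_mBG$ is injective on torsion \cite{Ad}, it comes from some $x\in\pi_mG=\pi_m^s$. By (1) and (2), the class $[x]\in\pi_{m+1}A(*)$ is the image of $\eta x\in\pi_{m+1}^s$. But $[x]$ maps to zero in $K_{m+1}(\Z)$, because $BG\to K(\Z)$ factors through $BGL_1(\Z)$. So by (4), $x$ has no $\mu_m$-component. Subtracting an element of $\operatorname{im}J$, we may assume that $x\in\pi_mC$. We must show that $x=0$.

\subsection{Counting free orbits}
Let $q>1$ be a power of $p$, and let $C_q$ be the cyclic group of order $q$. Define
\[
M_q\colon SG\xrightarrow{\ u\mapsto u^{\wedge q}\ }\Omega^\infty(\bS^{C_q})\longrightarrow Q(BC_{q+})\longrightarrow QS^0 .
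\]
The second map projects to the free summand of the tom Dieck splitting, and the third collapses $BC_q$. On finite sets, this operation sends $S$ to the set of free $C_q$-orbits in $S^q$. It takes $SG$ into $Q_0S^0$.

\begin{Lemma}\label{Lem:Mq}
If $[x]$ comes from $\pi_{m+1}^s$, then $(M_q)_*x=0$ for all large $q$.
\end{Lemma}

\begin{proof}
We use the trace $A(*)\to\Omega^\infty(\bS^{C_q})$ of \cite{BHM}. On $QS^0$ it is the unit, which has no free component. On $BG$ it is, by construction, the inclusion of constant loops into the free loop space $LBG$, followed by a map $LBG\to\Omega^\infty(\bS^{C_q})$. The latter is equivariant for $S^1\cong S^1/C_q$, and on based loops it is $u\mapsto u^{\wedge q}$.

On a spectrum with a circle action, let $\kappa$ be the degree one operator given by the Lie framed circle. Then $\kappa^2=\eta\kappa$, and $\kappa=\eta$ if the action is trivial. The $(m+2)$-skeleton of $LS^{m+1}$ is $S^m\vee S^{m+1}$. Let $\gamma$ and $c$ be the stable classes of these two spheres, given by based loops and constant loops. Evaluation at the base point of the loop shows that $\pm\kappa\gamma=c+\epsilon\eta\gamma$ with $\epsilon\in\Z/2$. The operator $\kappa+\eta$ kills $\kappa\gamma$ and $c$, whereas $(\kappa+\eta)\eta\gamma$ evaluates to $\eta\ne0$. So $c=\pm\kappa\gamma$.

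Let $x_q\in\pi_m^s(BC_{q+})$ be the image of $x$ under the first two maps defining $M_q$. We have shown that the free component of the trace of $[x]$ is $\pm\kappa x_q$, so $\kappa x_q=0$. On $BC_q=ES^1/C_q$ the operator $\kappa$ is the composite of the projection and the circle transfer,
\[
\pi_m^s(BC_{q+})\longrightarrow\pi_m^s(BS^1_+)\longrightarrow\pi_{m+1}^s(BC_{q+}).
\]
These transfers give a $p$-adic equivalence $\Sigma^{\infty+1}BS^1_+\to\operatorname{holim}_q\Sigma^\infty BC_{q+}$ \cite[Section 5]{BHM}. Hence, for large $q$, the transfer is injective on the finite $p$-torsion subgroup of $\pi_m^s(BS^1_+)$. Then $x_q$ maps to zero in $\pi_m^s(BS^1_+)$, and so also in $\pi_m^s$.
\end{proof}

The homotopy groups of $Q_0S^0$ are finite, so the set of homotopy classes of $p$-local maps $SG\to Q_0S^0$ is profinite. Let $\ell$ be a limit point of the sequence $M_q$. Then $\ell_*x=0$. We shall show that $\ell_*$ is injective on $\pi_*C$.

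\subsection{A computation in Burnside rings}
Let $V$ be an elementary abelian $p$-group, and let $I$ be the augmentation ideal of its Burnside ring over $\Z_p$. By the Segal conjecture \cite{AGM}, $[BV,Q_0S^0]=I$ and $[BV,SG]=1+I$. An element $u$ of the Burnside ring is determined by its \emph{marks} $u_H$, the numbers of points fixed by the subgroups $H\subset V$.

The ideal $I$ has basis $e_U=[V/U]-d_U$, for $U\subsetneq V$, where $d_U=|V/U|$. Since $e_U^2=-d_Ue_U$, it has divided powers. So $\exp y\in1+I$ for all $y\in I$ if $p$ is odd, and for all $y\in I$ with marks divisible by $4$ if $p=2$.

Let $R\subset I$ be the kernel of the map to the real representation ring. It consists of the elements whose marks vanish on cyclic subgroups. Let $I_1$ be the span of the $e_U$ with $d_U=p$. These correspond to the nontrivial irreducible rational representations, so $I=I_1\oplus R$.

A free orbit in $S^q$ fixed by $H$ determines a homomorphism $H\to C_q$. Sorting orbits by this homomorphism gives
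\[
M_q(u)_H=\frac1q\Bigl(u_H^q-u_H^{q/p}+(p-1)\sum_{[H:H']=p}\bigl(u_{H'}^{q/p}-u_H^{q/p}\bigr)\Bigr)
\]
for $V$-sets $u$. The formula extends to virtual $V$-sets, since both sides are polynomial. Letting $q\to\infty$, we find
\begin{equation}\label{Eq:ell}
\ell(u)=\lambda(\log u),\qquad \lambda(y)_H=\frac{p-1}{p}\Bigl(y_H+\sum_{[H:H']=p}(y_{H'}-y_H)\Bigr),
\end{equation}
where the logarithm is taken on marks. Comparing marks shows that
\begin{equation}\label{Eq:lambda}
\lambda(e_U)=\Bigl(1-\frac{d_U}{p}\Bigr)e_U+(p-1)\sum_{[U':U]=p}e_{U'},\qquad e_V=0 .
\end{equation}
By \eqref{Eq:ell}, $\lambda(I)\subset R$. By \eqref{Eq:lambda}, $\lambda$ kills $I_1$ and is invertible on $I/I_1$. So $\lambda$ restricts to an automorphism of $R$.

\begin{Lemma}\label{Lem:Burnside}
Every element of $1+R$ has the form $u\cdot(1+\ell(v))$, with $v\in1+R$ and with $u$ in the image of $[BV,SO]$.
\end{Lemma}

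\begin{proof}
Let $r\in R$. If $p$ is odd, write $r=\lambda(y)$ with $y\in R$, and take $v=\exp y$ and $u=1$.

Let $p=2$. Permutation modules over $\mathbb{F}_3$, with their standard inner products, define a ring homomorphism
\[
[V/U]\longmapsto(1+\varepsilon\log_2d_U)\sum_{\chi|_U=1}\chi
\]
to the group ring of the character group $\hat V$ over $\Z_2[\varepsilon]/(2\varepsilon,\varepsilon^2)$. It maps $R$ into the multiples of $\varepsilon$. For $r\in R$, let $\phi(r)$ be the coefficient of $\varepsilon$, with the trivial character omitted. This is a mod $2$ sum of characters, and $\phi$ is additive and vanishes on $R^2$.

Let $I'$ be the span of $2I_1$ and the $e_U$ with $d_U\ge4$. Then $\lambda(I')=R$. By \eqref{Eq:lambda}, for $y\in I'$ the sum $\phi(\lambda y)$ is the mod $2$ reduction of the real representation of $y$, again with the trivial character omitted. Suppose that $\phi(r)=0$, and write $r=\lambda(y)$ with $y\in I'$. We may then add an element of $2I_1$ to $y$ to achieve $y\in R\cap I'$. The marks of $y$ are divisible by $4$, so $r=\ell(\exp y)$.

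To reduce to this case, let $d_U=4$ and put $u_U=1+\lambda(e_U)$. Its mark at $H$ is $-1$ if $H$ maps onto $V/U$, and $1$ otherwise. So $u_U$ is the equivariant degree of $-\mathrm{id}$ on the representation $\R[V/U]$, and it comes from $[BV,SO]$. Multiplying $1+r$ by $u_U$ changes $\phi(r)$ by the sum of the three nontrivial characters of $V/U$. Such triples span all subsets of $\hat V-\{1\}$ with product $1$. By the previous paragraph, $\phi(R)$ is spanned by the sets of nontrivial characters of quotients of order at least four, and these have product $1$. So we can arrange $\phi(r)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:HW}]
Let $\rho\colon SG\to G/O\to C$ be the retraction, and put
\[
\Psi=\rho\circ(1+\ell)\circ\iota\colon C\longrightarrow C .
\]
We claim that $\Psi$ is surjective on $[BV,C]$. By (3) and the Atiyah--Segal completion theorem, $\iota$ maps $[BV,C]$ into $1+R$. Conversely, $e$ is trivial on any $v\in1+R$, so $v=u'\cdot\iota(c)$ with $c\in[BV,C]$ and $u'$ from $[BV,SO]$. The group $[BV,SO]$ has exponent at most two. Hence $\log u'=0$ and $\ell(v)=\ell(\iota c)$. Now given $c_0\in[BV,C]$, write $\iota(c_0)=u\cdot(1+\ell(v))$ as in Lemma \ref{Lem:Burnside}, and choose $c$ for this $v$. Then $\Psi(c)=c_0$, which proves the claim.

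The mod $p$ cohomology of the symmetric groups is detected on elementary abelian $p$-subgroups \cite{Q1}. So the cohomology of $Q_0S^0\simeq SG$, and of its retract $C$, is detected by maps from the spaces $BV$. By the claim, $\Psi^*$ is injective on $H^*(C;\Z/p)$. It is then bijective, since $C$ has finite type, and so $\Psi$ is a homotopy equivalence. As $\ell_*x=0$ and $x\in\pi_mC$, we conclude that $x=0$.
\end{proof}

\begin{thebibliography}{CDGG}
\bibitem[Ab]{Ab} M. Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. 175 (2012).
\bibitem[AACK]{AACK} M. Abouzaid, D. \'Alvarez-Gavela, S. Courte and T. Kragh, \emph{Normal invariant of nearby Lagrangians via twisted derivative}, arXiv:2505.12515.
\bibitem[ACGK]{ACGK} M. Abouzaid, S. Courte, S. Guillermou and T. Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, arXiv:2011.13178.
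\bibitem[Ad]{Ad} J. F. Adams, \emph{On the groups $J(X)$, IV}, Topology 5 (1966).
\bibitem[AGM]{AGM} J. F. Adams, J. H. Gunawardena and H. Miller, \emph{The Segal conjecture for elementary abelian $p$-groups}, Topology 24 (1985).
\bibitem[AG]{AG} D. \'Alvarez-Gavela, \emph{Framed bordism of Lagrangian homotopy spheres via generating functions}, arXiv:2606.02409.
\bibitem[B\"o]{Bo} M. B\"okstedt, \emph{The rational homotopy type of $\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$}, in Lecture Notes in Math. 1051 (1984).
\bibitem[BHM]{BHM} M. B\"okstedt, W. C. Hsiang and I. Madsen, \emph{The cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. 111 (1993).
\bibitem[BW]{BW} M. B\"okstedt and F. Waldhausen, \emph{The map $BSG\to A(*)\to QS^0$}, in Ann. of Math. Stud. 113 (1987).
\bibitem[BL]{BL} W. Browder and G. R. Livesay, \emph{Fixed point free involutions on homotopy spheres}, T\^ohoku Math. J. 25 (1973).
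\bibitem[Br]{Br} E. H. Brown, \emph{Generalizations of the Kervaire invariant}, Ann. of Math. 95 (1972).
\bibitem[CDGG]{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini and R. Golovko, \emph{Floer homology and Lagrangian concordance}, arXiv:1501.04258.
\bibitem[CS]{CS} S. Courte and V. Shende, \emph{A topological classification of generating functions}, arXiv:2606.00687.
\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, arXiv:1205.5544.
\bibitem[EEMS]{EEMS} T. Ekholm, Y. Eliashberg, E. Murphy and I. Smith, \emph{Constructing exact Lagrangian immersions with few double points}, arXiv:1303.0588.
\bibitem[ES1]{ES1} T. Ekholm and I. Smith, \emph{Exact Lagrangian immersions with a single double point}, arXiv:1111.5932.
\bibitem[ES2]{ES2} T. Ekholm and I. Smith, \emph{Exact Lagrangian immersions with one double point revisited}, arXiv:1211.1715.
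\bibitem[Gu]{Gu} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).
\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).
\bibitem[Ig]{Ig} K. Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory 2 (1988).
\bibitem[JR]{JR} J. Jones and E. Rees, \emph{A note on the Kervaire invariant}, Bull. London Math. Soc. 7 (1975).
\bibitem[KM]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres, I}, Ann. of Math. 77 (1963).
\bibitem[Kr]{Kr} T. Kragh, \emph{Generating functions in $\R^{2n}$ and the Hatcher--Waldhausen map}, arXiv:1804.02557.
\bibitem[Li]{Li} W. Li, \emph{Estimating Reeb chords using microlocal sheaf theory}, arXiv:2106.04079.
\bibitem[Lu]{Lu} J. Lurie, \emph{Spectral algebraic geometry}, book draft, 2018.
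\bibitem[Ma]{May} J. P. May, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577 (1977).
\bibitem[Mi]{Mi} S. Mitchell, \emph{The Morava $K$-theory of algebraic $K$-theory spectra}, $K$-Theory 3 (1990).
\bibitem[Q1]{Q1} D. Quillen, \emph{The Adams conjecture}, Topology 10 (1971).
\bibitem[Q2]{Q2} D. Quillen, \emph{Letter to Milnor on $\mathrm{Im}(\pi_iO\to\pi_i^s\to K_i\Z)$}, in Lecture Notes in Math. 551 (1976).
\bibitem[Se]{Se} G. Segal, \emph{Operations in stable homotopy theory}, in London Math. Soc. Lecture Note Ser. 11 (1974).
\bibitem[W1]{W1} F. Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, in CMS Conf. Proc. 2, Part 1 (1982).
\bibitem[W2]{W2} F. Waldhausen, \emph{Operations in the algebraic $K$-theory of spaces}, in Lecture Notes in Math. 967 (1982).
\bibitem[WJR]{WJR} F. Waldhausen, B. Jahren and J. Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Stud. 186 (2013).
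\end{thebibliography}

\end{document}
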